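\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title{From Brans--Dicke theory to the Newtonian $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every collision-free motion of $N$ Newtonian point masses, on any finite time interval, is a limit of exact solutions of the full Brans--Dicke equations. The solutions contain $N$ self-gravitating bodies of collisionless matter, of size $r$. For a sufficiently large speed of light, their centres obey Newton's law, and the rescaled logarithm of the scalar field is the Newtonian potential, with errors $O(r^5)$. The result is uniform in $\omega>-3/2$ and also covers general relativity.
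\end{abstract}

\section{Comparison with Newton's theory}

Jordan \cite{Jordan}, and after him Brans and Dicke \cite{BD}, replaced the gravitational constant by a field $\Phi$. Their theory is defined by the action\footnote{The signature is $(-+++)$. Greek indices run from 0 to 3, small Roman indices from 1 to 3, and $I,J$ label the bodies. The measured Newton constant is 1. We put $\eps=1/c$ and $x^0=t/\eps$, so that $\partial_0=\eps\partial_t$ and a mass $m$ enters the action as the length $\eps^2m$.}
\begin{equation}\label{action}
S=\frac1{16\pi}\int\Big(\Phi\tilde R-\frac{\omega}{\Phi}\,\tilde g^{\mu\nu}\partial_\mu\Phi\,\partial_\nu\Phi\Big)\sqrt{-\tilde g}\,d^4x+S_m[\tilde g].
\end{equation}
Newton's theory of $N$ bodies, on the other hand, is the system
\begin{equation}\label{newton}
\ddot q_I=-\sum_{J\ne I}m_J\frac{q_I-q_J}{|q_I-q_J|^3}.
\end{equation}
Kozyrev \cite{Kozyrev} proposed to pass from (\ref{action}) to (\ref{newton}) by fixing a flat metric and reading the scalar as the Newtonian potential. That argument omits the equations obtained by varying the metric, drops the time derivatives of the scalar, and inserts its coupling to the particles by hand. Here we keep all the field equations and prove that every solution of (\ref{newton}) is recovered from them.

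Formal derivations of (\ref{newton}) and of its corrections are classical \cite{EIH,DEF}. Rigorous Newtonian limits were obtained by Rendall \cite{Rendall} for the Einstein--Vlasov system, by Oliynyk \cite{Oliynyk} for the Einstein--Euler system (see the review \cite{OS}), and by Calogero and Lee \cite{CL} for scalar gravity. These theorems lead to a Newtonian continuum on a time interval independent of $c$. They do not lead to point masses. The rigorous results \cite{Stuart,Hintz} on small bodies concern geodesic motion in a given background.

Within Newtonian theory, Campos, del Pino and Dolbeault \cite{CDD} constructed collisionless bodies near rigidly rotating solutions of (\ref{newton}), and Miao and Shahshahani \cite{MS} studied the tidal energy of two incompressible bodies. For the Hartree equation there is a point-particle limit \cite{FTY}, and there are solitons following unbound orbits \cite{KMR,Wu1} or, for a finite time, Kepler ellipses \cite{Wu2}. To our knowledge, arbitrary solutions of (\ref{newton}) have not been derived rigorously from the Brans--Dicke or the Einstein equations. The difficulty is that a body of fixed mass and size $r$ has an internal time scale $r^{3/2}$. It must therefore survive the tides of the other bodies for about $r^{-3/2}$ internal periods. We first obtain the Poisson equation on an arbitrary time interval, then show that the bodies survive, and finally state Newton's law as a theorem.

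\medskip

For $\omega>-3/2$ introduce the Einstein-frame variables (cf.\ \cite{DEF})
\begin{equation}\label{frame}
\beta=\frac1{2\omega+4},\qquad \tilde g=e^{2\beta\psi}g,\qquad
\Phi=\Phi_\infty e^{-2\beta\psi},\qquad \Phi_\infty=\frac1{1-\beta}.
\end{equation}
Up to a divergence, the gravitational Lagrangian becomes $(16\pi)^{-1}[R/(1-\beta)-2\beta(\partial\psi)^2]\sqrt{-g}$. The Brans--Dicke equations are thus equivalent to
\begin{equation}\label{field}
R_{\mu\nu}=(1-\beta)\Big[2\beta\,\partial_\mu\psi\,\partial_\nu\psi+8\pi\big(T_{\mu\nu}-\tfrac12Tg_{\mu\nu}\big)\Big],
\qquad \Box_g\psi=-4\pi T,
\end{equation}
where indices are moved with $g$. We allow $0\le\beta\le1$. The value $\beta=0$ is general relativity, with $\psi$ a test field.

Matter is an aggregate of particles moving on geodesics of $\tilde g$. Their future-directed momenta per unit mass satisfy $g^{\mu\nu}p_\mu p_\nu=-e^{2\beta\psi}$. Write $p_i=\eps v_i$ and $-p_0=1+\eps^2H(t,x,v)$. The geodesic equations are then $\dot x=\nabla_vH$, $\dot v=-\nabla_xH$. The density $f(t,x,v)\ge0$ of rest mass in phase space obeys
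\begin{equation}\label{vlasov}
\partial_tf+\{f,H\}=0,\qquad
T_{\mu\nu}=\eps^2\int f\,\frac{p_\mu p_\nu}{\sqrt{-g}\,p^0}\,dv,
\end{equation}
with $\{f,H\}=\nabla_vH\cdot\nabla_xf-\nabla_xH\cdot\nabla_vf$. Conservation of the Jordan-frame stress tensor $e^{-2\beta\psi}T_{\mu\nu}$ follows from (\ref{vlasov}) and reads
\begin{equation}\label{cons}
\nabla^\mu T_{\mu\nu}=\beta T\,\partial_\nu\psi .
\end{equation}

No exactly flat metric gives Newtonian motion. If $\tilde g$ is flat, the particles move uniformly. If $g=\eta$ and $\beta<1$, the $00$ component of the Einstein tensor gives $\beta\sum_\mu(\partial_\mu\psi)^2+8\pi T_{00}=0$, so that $f=0$. A limit is therefore unavoidable.

Put $\rho_f=\int f\,dv$ and $j_f=\int vf\,dv$. The Newtonian counterpart of (\ref{field}), (\ref{vlasov}) is the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_t\bar f+\{\bar f,\bar H\}=0,\qquad \bar H=\tfrac12|v|^2+U,\qquad \triangle U=4\pi\rho_{\bar f},
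\end{equation}
with $U\to0$ at infinity. For every datum $0\le f^\circ\in C_c^\infty(\RR^6)$ it has a global smooth solution, whose support is bounded on bounded time intervals \cite{Pf,Sch}.

To compare the two systems, write
\[
g=\eta+\eps^2h,\qquad \psi=\eps^2u,\qquad A=(h_{\mu\nu},u),\qquad
\mathbf e=\big(-2(1-\beta)\delta_{\mu\nu},\,1\big).
\]
For $k(t,\cdot)\in L^6(\RR^3)$ let $|k|_s=\|\partial k\|_{H^s(\RR^3)}$, where $\partial=(\eps\partial_t,\nabla)$. Fix an integer $s\ge7$. By Sobolev's inequalities, $|k|_s$ controls $k$ in $L^6$, in $W^{1,\infty}$ and in $H^{s+1}$ of any fixed ball.

\begin{proposition}\label{P1}
Let $0\le f^\circ\in C_c^\infty(\RR^6)$ and $t_1>0$ be arbitrary. There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$ and $0\le\beta\le1$, equations (\ref{field}), (\ref{vlasov}) have a classical solution on $[0,t_1]\times\RR^3$ with $f(0)=f^\circ$ and
\begin{equation}\label{limit}
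|A-U\mathbf e|_s+\|f-\bar f\|_{H^s(\RR^6)}\le C\eps .
\end{equation}
Each particle path $x(t)$ issuing from the support of $f^\circ$ differs by at most $C\eps$ in $C^2([0,t_1])$ from the path of (\ref{VP}) with the same initial $(x,v)$.
\end{proposition}

The proof uses two known devices: subtraction of the Newtonian potential in harmonic coordinates \cite{Oliynyk}, and an integration by parts in time in the energy estimate \cite{Rendall}. Until the end of this proof, constants may depend on $f^\circ,t_1,s$, but not on $\eps$ or $\beta$ unless indicated.

Let $\Gamma_\nu=g_{\nu\lambda}g^{\kappa\mu}\Gamma^\lambda_{\kappa\mu}$. The reduced equations arise from (\ref{field}) on replacing $R_{\mu\nu}$ by $R_{\mu\nu}-\nabla_{(\mu}\Gamma_{\nu)}$. This expression equals $-\frac12g^{\kappa\lambda}\partial_\kappa\partial_\lambda g_{\mu\nu}$ plus terms quadratic in $\partial g$. Both $p_0$ and the factor multiplying $f$ in (\ref{vlasov}) are smooth functions of $(\eps^2A,\eps v)$. Taylor's formula gives, up to $O(\eps^2)$,
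\[
\eps^{-2}T_{00}=\rho_f,\qquad \eps^{-2}T_{0i}=-\eps (j_f)_i,\qquad \eps^{-2}T_{ij}=0,\qquad \eps^{-2}T=-\rho_f .
\]
After division by $-g^{00}$, the reduced equations and the Hamiltonian take the form
\begin{gather}
L_AA=4\pi\rho_f\,\mathbf e+\eps Bj_f+\eps^2\mathcal R[A,f],\label{red}\\
H=\tfrac12|v|^2+\beta u-\tfrac12h_{00}+\eps\,\Xi(A,v),\label{ham}
\end{gather}
where
\begin{gather*}
L_A=-\partial_0^2+\triangle+\eps^2c^{i\lambda}(A)\,\partial_i\partial_\lambda,\qquad c^{ij}=c^{ji},\\
\mathcal R[A,f]=\int f\,\Theta(A,v)\,dv+Q(A)(\partial A,\partial A).
\end{gather*}
Here $Bj$ has $0i$ components $16\pi(1-\beta)j_i$ and no others, and $Q(A)$ is a quadratic form. On bounded sets of $(A,v)$, the functions $c,\Xi,\Theta,Q$ are smooth, with all derivatives bounded uniformly in $\beta$ and small $\eps$. For $A=U\mathbf e$ we have $\beta u-\frac12h_{00}=U$.

\begin{lemma}\label{L1}
For small $\eps$ there are smooth data $(A,\partial_0A)$ at $t=0$ which, together with $f^\circ$, satisfy the constraint equations, the condition $\Gamma_\nu=0$, and $|A-U\mathbf e|_s\le C\eps$.
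\end{lemma}

\begin{proof}
We use the conformal method with a flat background \cite{CB}. Solve $\triangle Y+\frac13\nabla\operatorname{div}Y=8\pi j_{f^\circ}$ by convolution with the fundamental solution, which is homogeneous of degree $-1$. Then
\[
\Pi_{ij}=\partial_iY_j+\partial_jY_i-\tfrac23\delta_{ij}\operatorname{div}Y
\]
is trace free, has divergence $8\pi j_{f^\circ}$, and is $O(|x|^{-2})$ with all its derivatives. With $\chi=1+\eps^2z$, prescribe
\begin{gather*}
g_{00}=-\chi^{-4},\qquad g_{0i}=0,\qquad g_{ij}=\chi^4\delta_{ij},\qquad u=U,\\
\partial_0g_{0\mu}=0,\qquad \partial_0g_{ij}=-2(1-\beta)\eps^3\chi^{-4}\Pi_{ij},\qquad \partial_0u=0 .
\end{gather*}
Then $\sqrt{-g}\,g^{ij}=\delta^{ij}$ and $\partial_0(\sqrt{-g}\,g^{0\mu})=0$, so $\Gamma_\nu=0$. The second fundamental form is $K_{ij}=(1-\beta)\eps^3\chi^{-2}\Pi_{ij}$. Its covariant divergence is $8\pi(1-\beta)\eps^3\chi^{-6}j_{f^\circ}$, which is the momentum constraint. The Hamiltonian constraint is
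\begin{align*}
-8\triangle z=(1-\beta)\Big[&\frac{16\pi}{\chi}\int f^\circ\big(e^{2\beta\eps^2U}+\eps^2\chi^{-4}|v|^2\big)^{1/2}dv\\
&+2\beta\eps^2\chi|\nabla U|^2+(1-\beta)\eps^4\chi^{-7}|\Pi|^2\Big].
\end{align*}
For $z=-\frac12(1-\beta)U+\eps^2z_1$ it reads $\triangle z_1=\Psi(x,z)$. For bounded $z$, the function $\Psi$ and each of its derivatives are bounded by $C(1+|x|)^{-4}$.

Hence $z_1\mapsto\triangle^{-1}\Psi$ maps a fixed large ball of bounded continuous functions into itself, with Lipschitz constant $O(\eps^2)$. Its fixed point satisfies $|z_1|\le C(1+|x|)^{-1}$. Since $\Psi$ is bounded in $L^{6/5}\cap L^2$, $\nabla z_1$ is bounded in $H^1$. Differentiating the equation bounds it inductively in every $H^l$. Thus $\nabla(A-U\mathbf e)=O(\eps^2)$ and $\partial_0A=O(\eps)$ in $H^s$.

Finally, conservation of mass gives $\int\partial_t^l\rho_{\bar f}\,dx=0$ for $l\ge1$. Therefore $\partial_t^lU=O(|x|^{-2})$ with all its derivatives, and
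\begin{equation}\label{Ubound}
\|\nabla U\|_{H^{s+1}}+\|\partial_tU\|_{H^{s+1}}+\|\partial_t^2U\|_{H^s}\le C\quad\text{on }[0,t_1].
\end{equation}
In particular $\partial_0U=O(\eps)$ in $H^s$.
\end{proof}

\begin{lemma}\label{L2}
Let $|A|_s\le M$ on $[0,t_1]$, and let $L_Ak=S+\eps^2W$ with $S(t,\cdot)$ supported in a fixed ball. For small $\eps$, with $C$ depending also on $M$ and the ball,
\[
|k(t)|_s\le C\Big(|k(0)|_s+\|S(0)\|_{H^{s-1}}+\int_0^t\big(\|\partial_tS\|_{H^{s-1}}+\eps\|W\|_{H^s}\big)dt'\Big).
\]
\end{lemma}

\begin{proof}
Put $k_\alpha=\nabla^\alpha k$ and
\[
\mathcal E=\frac12\sum_{|\alpha|\le s}\int\Big(|\partial_0k_\alpha|^2+(\delta^{ij}+\eps^2c^{ij})\,\partial_ik_\alpha\cdot\partial_jk_\alpha\Big)dx .
\]
This is comparable to $|k|_s^2$. Apply $\nabla^\alpha$ to the equation, multiply by $-\partial_tk_\alpha=-\eps^{-1}\partial_0k_\alpha$, and integrate. Each error term containing $c$ or $W$ carries the factor $\eps^{-1}\eps^2$. Moreover $\|\partial c\|_\infty\le C$, and Moser's inequality gives $\|[\nabla^\alpha,c]\nabla\partial k\|_2\le C|k|_s$. Hence
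\[
\frac{d\mathcal E}{dt}=-\langle\partial_tk,S\rangle+O\big(\eps|k|_s^2+\eps|k|_s\|W\|_{H^s}\big),
\]
where $\langle k,S\rangle=\sum_{|\alpha|\le s}\int k_\alpha\cdot\nabla^\alpha S\,dx$.

We have $|\langle k,S\rangle|\le C|k|_s\|S\|_{H^{s-1}}$. For $\alpha\neq0$ this follows by moving one derivative onto $k$, and for $\alpha=0$ from the $L^6$ bound and the support of $S$. The same holds for $\partial_tS$. Now write $\langle\partial_tk,S\rangle=\frac d{dt}\langle k,S\rangle-\langle k,\partial_tS\rangle$ and integrate in time. If $n=\sup_{[0,t]}|k|_s$ and $b$ is the bracket in the statement, we obtain $n^2\le Cnb+C\eps t_1n^2$. The last term is absorbed for small $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We iterate on the whole interval $[0,t_1]$, starting from $A^0=U\mathbf e$. Given $A^n$, let $f^n$ solve (\ref{vlasov}) with datum $f^\circ$ and with the Hamiltonian $H^n$ of $A^n$. Let $A^{n+1}$ solve the linear wave equation
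\[
L_{A^n}A^{n+1}=4\pi\rho_{f^n}\mathbf e+\eps Bj_{f^n}+\eps^2\mathcal R[A^n,f^n]
\]
with the data of Lemma \ref{L1}. Put $k^n=A^n-U\mathbf e$ and $a_n(t)=\sup_{[0,t]}|k^n|_s$. Assume that $a_n(t_1)\le\eps^{1/2}$. The constants below do not depend on $n$.

Let $\mathcal B\subset\RR^6$ be a ball containing the unit neighbourhood of the support of $\bar f(t)$ for all $t\le t_1$. By (\ref{ham}),
\begin{equation}\label{dH}
\|H^n-\bar H\|_{H^{s+1}(\mathcal B)}\le C(\eps+a_n).
\end{equation}
The two Hamiltonian vector fields thus differ by $O(\eps^{1/2})$ on $\mathcal B$. By Gronwall's inequality, $f^n$ is supported inside $\mathcal B$ for small $\eps$. The difference $\varphi=f^n-\bar f$ vanishes initially and solves
\[
\partial_t\varphi+\{\varphi,H^n\}=-\{\bar f,H^n-\bar H\}.
\]
The transporting field is divergence free and bounded in $H^s(\mathcal B)$, and $s>6/2+1$. The usual $H^s$ estimate for transport equations, and then the equation itself, give
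\begin{equation}\label{df}
\|\varphi(t)\|_{H^s}+\|\partial_t\varphi(t)\|_{H^{s-1}}\le C\big(\eps+a_n(t)\big).
\end{equation}

Since $\triangle U=4\pi\rho_{\bar f}$, we have $L_{A^n}k^{n+1}=S+\eps^2W$ with
\[
S=4\pi\rho_\varphi\mathbf e+\eps Bj_{f^n},\qquad
W=\mathcal R[A^n,f^n]+\big(\partial_t^2U-c^{i\lambda}\partial_i\partial_\lambda U\big)\mathbf e .
\]
By (\ref{Ubound}), (\ref{df}) and Moser's inequalities,
\[
\|W\|_{H^s}\le C,\qquad \|S(0)\|_{H^{s-1}}\le C\eps,\qquad \|\partial_tS\|_{H^{s-1}}\le C(\eps+a_n).
\]
Lemmas \ref{L1} and \ref{L2} yield $a_{n+1}(t)\le C_0\eps+C_0\int_0^ta_n\,dt'$. Choose $\eps$ so small that $C_0\eps e^{C_0t_1}\le\eps^{1/2}$. Since $a_0=0$, induction gives $a_n(t)\le C_0\eps e^{C_0t}$ for all $n$.

Now fix $\eps$, and let $d_n(t)=\sup_{[0,t]}|A^{n+1}-A^n|_{s-1}$. Subtract the equations for consecutive iterates. The ordinary energy estimates at order $s-1$, together with the bounds at order $s$, give for $n\ge1$
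\[
\|(f^n-f^{n-1})(t)\|_{H^{s-1}}+d_n(t)\le C_\eps\int_0^td_{n-1}\,dt' .
\]
Hence $d_n(t_1)\le C(C_\eps t_1)^n/n!$, and the iterates converge at order $s-1$, uniformly in time. The limit solves (\ref{vlasov}), (\ref{red}), and satisfies (\ref{limit}) by weak lower semicontinuity. Since $s\ge7$, the equations show that $A\in C^3$ and $f\in C^1$.

It remains to check the gauge. By (\ref{cons}) and the equation for $\psi$, the tensor
\[
2\beta\big(\partial_\mu\psi\,\partial_\nu\psi-\tfrac12g_{\mu\nu}(\partial\psi)^2\big)+8\pi T_{\mu\nu}
\]
has divergence $2\beta(\Box_g\psi+4\pi T)\partial_\nu\psi=0$. The Bianchi identity then gives $\Box_g\Gamma_\nu+R_\nu{}^\mu\Gamma_\mu=0$. At $t=0$ we have $\Gamma_\nu=0$, and the constraints imply $\partial_0\Gamma_\nu=0$ in the standard way \cite{CB}. So $\Gamma_\nu$ vanishes identically and (\ref{field}) holds.

Finally, (\ref{limit}), (\ref{dH}) and Gronwall's inequality show that corresponding characteristics $(x,v)$ differ by $O(\eps)$. Along them, $\dot x=v+\eps\nabla_v\Xi$ and $\dot v=-\nabla U+O(\eps)$. By (\ref{limit}) and (\ref{Ubound}), $\partial_tA$ is bounded. Therefore $\ddot x=-\nabla U+O(\eps)$, which proves the last assertion.
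\end{proof}

Thus the scalar $u$ obeys the Poisson equation in the limit, for as long as we wish. We now build the bodies, starting from a ground state of (\ref{VP}). Let
\[
D(\sigma)=\iint\frac{\sigma(y)\sigma(y')}{|y-y'|}\,dy\,dy',\qquad
a=\sup\big\{D(\sigma):\ \sigma\ge0,\ \|\sigma\|_1=\|\sigma\|_{5/3}=1\big\}.
\]
We use the following facts from Carlen, Lewin, Lieb and Seiringer \cite[Theorem 1 and Section 2.1]{CLLS}, for the Coulomb kernel in $\RR^3$ and the exponent $5/3$. The supremum is attained, uniquely up to translations, by a radial decreasing function $\ell$ of compact support. It satisfies $\frac{5a}{12}\ell^{2/3}=[\ell*|y|^{-1}-\mu]_+$ for some $\mu>0$. With $\ell_{\lambda,z}(y)=\lambda^3\ell(\lambda(y-z))$, there is $c_0>0$ such that
\begin{equation}\label{LE}
\int\sigma^{5/3}dy-\Big(\frac{D(\sigma)}a\Big)^2\ge c_0\inf_{\lambda>0,\,z\in\RR^3}\big\|\sigma^{5/6}-\ell_{\lambda,z}^{5/6}\big\|_2^2
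\end{equation}
for every $0\le\sigma\in L^{5/3}$ of mass one.

Choose $\lambda_*$ so that the support of $\sigma_*=\ell_{\lambda_*,0}$ is the closed unit ball, and define $\kappa$ and $\Lambda$ by
\[
\kappa=\frac a{4\lambda_*}=\frac3{10}\Big(\frac3{4\pi\Lambda}\Big)^{2/3}.
\]
The potential $V_*=-\sigma_**|y|^{-1}$ increases with $|y|$ and equals $-1/|y|$ for $|y|\ge1$. The equation for $\ell$ becomes $\frac53\kappa\sigma_*^{2/3}=[-1-V_*]_+$. It shows that $\sigma_*$ is bounded, and hence Lipschitz. It also shows that $\sigma_*$ is the spatial density of
\[
F_*(y,w)=\Lambda\,\mathbf 1_{\{e_*\le-1\}},\qquad e_*(y,w)=\tfrac12|w|^2+V_*(y).
\]
For a distribution $F(y,w)$, put $\sigma=\int F\,dw$, $\cJ=\int wF\,dw$ and
\[
X(F)=\frac12\iint|w|^2F\,dy\,dw-\frac12D(\sigma)+\kappa\lambda_*^2 .
\]
The kinetic energy of $F_*$ is $\kappa\int\sigma_*^{5/3}=\kappa\lambda_*^2$, and $D(\sigma_*)=a\lambda_*$. Hence $X(F_*)=0$. The next lemma combines (\ref{LE}) with the reduction to spatial densities that is familiar from the energy--Casimir method \cite{Rein}.

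\begin{lemma}\label{L3}
Let $0\le F\le\Lambda$ have mass one and compact support contained in $\{|y|\le3\}$, and let $\int y\,\sigma\,dy=0$. Then, with an absolute constant $C$,
\[
\int\frac{|\cJ|^2}{\sigma}\,dy+\|\sigma-\sigma_*\|_1^2\le C\,X(F).
\]
\end{lemma}

\begin{proof}
Fix $y$. Under the constraints $0\le F\le\Lambda$ and $\int F\,dw=\sigma$, the second moment in $w$ about any point is smallest when $F$ fills a ball centred at that point. Taking the point $\cJ/\sigma$, we get
\[
\frac12\int|w|^2F\,dw\ge\frac{|\cJ|^2}{2\sigma}+\kappa\sigma^{5/3}.
\]
So $X(F)\ge\int|\cJ|^2/(2\sigma)\,dy+\kappa\theta^2$, where, with $\lambda_\sigma=D(\sigma)/a$,
\[
\theta^2=\Big(\int\sigma^{5/3}dy-\lambda_\sigma^2\Big)+(\lambda_\sigma-\lambda_*)^2 .
\]
Both terms are nonnegative. We must show that $\|\sigma-\sigma_*\|_1\le C\theta$. If $\theta=0$, this follows from the uniqueness of $\ell$. Since the left side is at most 2, we may assume that $\theta>0$ is small.

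By (\ref{LE}) there are $\lambda,z$ with $\|\sigma^{5/6}-\ell_{\lambda,z}^{5/6}\|_2\le C\theta$. We have $\|\ell_{\lambda,z}^{5/6}\|_2=\lambda$ and $\big|\|\sigma^{5/6}\|_2-\lambda_*\big|\le2\theta$. Hence $|\lambda-\lambda_*|\le C\theta$, and both supports have bounded diameter. The pointwise inequality
\[
|\sigma-\ell_{\lambda,z}|\le\tfrac65(\sigma+\ell_{\lambda,z})^{1/6}\,\big|\sigma^{5/6}-\ell_{\lambda,z}^{5/6}\big|
\]
and H\"older's inequality give $\|\sigma-\ell_{\lambda,z}\|_1\le C\theta$. In particular the supports meet, so $z$ is bounded. Then $|z|=|\int y\,(\ell_{\lambda,z}-\sigma)\,dy|\le C\theta$. As $\ell$ is Lipschitz with compact support, $\|\ell_{\lambda,z}-\sigma_*\|_1\le C\theta$.
\end{proof}

From now on, fix masses $m_I>0$ and a solution $q_I(t)$ of (\ref{newton}) without collisions on $[0,t_1]$. Fix also any $d>0$ such that $|q_I-q_J|\ge4d$ for $I\ne J$ on this interval. Constants, including those in $O(\cdot)$, depend only on these objects.

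\begin{proposition}\label{P2}
For every small $r>0$ there are $0\le f_I^\circ\in C_c^\infty(\RR^6)$, of masses $m_I$, with the following properties. Let $\bar f$ solve (\ref{VP}) with datum $\sum_If_I^\circ$. Let $\bar f_I$ be the transport of $f_I^\circ$ by its flow, and let $\xi_I=m_I^{-1}\iint x\bar f_I\,dx\,dv$. Then on $[0,t_1]$ the function $\bar f_I$ is supported in $|x-\xi_I|\le2r$, and
\[
\|\xi_I-q_I\|_{C^2}\le Cr^5 .
\]
Moreover $\big|U+\sum_Im_I/|x-q_I|\big|\le Cr^5$ wherever $\min_I|x-q_I|\ge d$.
\end{proposition}

\begin{proof}
\emph{Step 1: comoving variables.} For the body $I$, put $\nu_I=(m_I/r^3)^{1/2}$ and
\[
\tau=\nu_It,\qquad x=\xi_I+ry,\qquad v=\dot\xi_I+r\nu_Iw,\qquad
\bar f_I=\frac{m_I}{r^6\nu_I^3}\,F_I(\tau,y,w).
\]
Then $F_I$ has mass one and zero mean in $y$ and in $w$.

We prescribe $\xi_I(0)=q_I(0)$ and $\dot\xi_I(0)=\dot q_I(0)$. For $F_I(0)$ we take the convolution of $F_*$ with a nonnegative even mollifier. The mollifier is chosen so narrow that
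\begin{equation}\label{data}
X(F_I(0))\le r^6,\qquad e_*\le-\tfrac34\ \text{ on the support of }F_I(0).
\end{equation}
The bound $0\le F_I\le\Lambda$ holds initially and is preserved by transport.

Let $w_0^2=2|V_*(0)|$. Let $[0,t']\subset[0,t_1]$ be the largest interval on which, for all $I$,
\begin{equation}\label{boot}
\operatorname{supp}F_I\subset\{|y|\le3,\ |w|\le w_0\},\qquad |\xi_I-q_I|+|\dot\xi_I-\dot q_I|\le r .
\end{equation}
These bounds are strict at $t=0$. We shall improve them on $[0,t']$, so that $t'=t_1$ by continuity. On this interval $\tau\le Cr^{-3/2}$, and $\sigma_I$ and $\cJ_I$ are uniformly bounded. In Steps 2--4 we drop the index $I$ from $F$, $\sigma$ and $\cJ$.

\emph{Step 2: the tidal field.} Let $U^I$ be the potential of the other bodies. The total self-force vanishes, so
\begin{equation}\label{cm}
\ddot\xi_I=-\int\sigma(y)\,\nabla U^I(t,\xi_I+ry)\,dy .
\end{equation}
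With $V=-\sigma*|y|^{-1}$, the characteristics of $F$ are therefore
\[
\frac{dy}{d\tau}=w,\qquad \frac{dw}{d\tau}=-\nabla V-\nabla P+b,\qquad b(\tau)=\int\sigma\nabla P\,dy,
\]
where
\[
P(\tau,y)=\frac r{m_I}\Big[U^I(t,\xi_I+ry)-U^I(t,\xi_I)-ry\cdot\nabla U^I(t,\xi_I)\Big].
\]
For $|x-\xi_I|\le d$, the function $U^I$ is harmonic, with bounded spatial derivatives.

The derivative $\partial_t\nabla^2U^I$ is bounded there too, although the internal velocities are of order $r^{-1/2}$. Indeed, let $\phi(x')=-\nabla_x^2|x-x'|^{-1}$. By the continuity equation, the body $J$ contributes
\[
\iint\bar f_J\,v\cdot\nabla\phi\,dx'\,dv=m_J\int\big(\sigma_J\dot\xi_J+r\nu_J\cJ_J\big)\cdot\nabla\phi(\xi_J+ry)\,dy .
\]
The first term is bounded. The second is $O(r^2\nu_J)=O(r^{1/2})$, because $\int\cJ_J\,dy=0$. Taylor's formula now gives, for $|y|\le3$,
\begin{equation}\label{tide}
|P|+|\nabla P|+|b|\le Cr^3,\qquad |\partial_\tau P|\le Cr^{9/2}.
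\end{equation}

\emph{Step 3: the work done by the tides.} From $\partial_\tau\sigma=-\operatorname{div}\cJ$ and $\int\cJ\,dy=0$ we find $dX/d\tau=-\int\cJ\cdot\nabla P\,dy$. Equivalently,
\begin{equation}\label{work}
\frac d{d\tau}\Big(X+\int\sigma P\,dy\Big)=\int\sigma\,\partial_\tau P\,dy .
\end{equation}
Both $P$ and $\partial_\tau P$ are harmonic in $y$ and vanish at $y=0$. Their integrals against the radial function $\sigma_*$ are zero, so we may replace $\sigma$ by $\sigma-\sigma_*$ in both integrals.

Let $\delta$ be the supremum of $\|\sigma-\sigma_*\|_1$ over the interval considered. Integrating (\ref{work}) with the help of (\ref{data}), (\ref{tide}) and $\tau\le Cr^{-3/2}$, we get $X\le r^6+Cr^3\delta$. Lemma \ref{L3} gives $\delta^2\le C(r^6+r^3\delta)$. Hence $\delta\le Cr^3$ and $X\le Cr^6$. Since $\sigma$ is bounded, Lemma \ref{L3} yields
\begin{equation}\label{close}
\|\sigma-\sigma_*\|_1+\|\cJ\|_2\le Cr^3 .
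\end{equation}

\emph{Step 4: no particle escapes.} Split the integral for $V-V_*$ at $|y-y'|=r$, and that for $\partial_\tau V$ at $|y-y'|=r^2$. By (\ref{close}),
\begin{align*}
|V-V_*|&\le Cr^2\|\sigma-\sigma_*\|_\infty+r^{-1}\|\sigma-\sigma_*\|_1\le Cr^2,\\
|\partial_\tau V|&\le\int\frac{|\cJ(y')|}{|y-y'|^2}\,dy'\le Cr^2\|\cJ\|_\infty+Cr^{-1}\|\cJ\|_2\le Cr^2 .
\end{align*}
Along any characteristic in the support of $F$,
\[
\frac d{d\tau}\Big(\frac12|w|^2+V\Big)=\partial_\tau V+w\cdot(b-\nabla P)=O(r^2).
\]
So $e_*$ changes by at most $Cr^2+Cr^2r^{-3/2}\le Cr^{1/2}$ during the whole motion. By (\ref{data}), $e_*\le-\frac12$ on the support of $F$ when $r$ is small. This forces $|y|\le2$ and $|w|^2\le w_0^2-1$, which improves the first part of (\ref{boot}).

\emph{Step 5: the centres.} With $\mathcal K(x)=x/|x|^3$, equation (\ref{cm}) reads
\[
\ddot\xi_I=-\sum_{J\ne I}m_J\iint\sigma_I(y)\,\sigma_J(y')\,\mathcal K\big(\xi_I-\xi_J+r(y-y')\big)\,dy\,dy' .
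\]
Each difference $\sigma_I-\sigma_*$ has zero mass and zero first moment. By Taylor's formula and (\ref{close}), replacing $\sigma_I$ and then $\sigma_J$ by $\sigma_*$ changes the integral by $O(r^2\cdot r^3)$. After this replacement the integral equals $\mathcal K(\xi_I-\xi_J)$, because $\mathcal K$ is harmonic away from the origin.

Thus the $\xi_I$ solve (\ref{newton}) with an error $O(r^5)$ and have the same initial data as the $q_I$. Gronwall's inequality and the equation give $\|\xi_I-q_I\|_{C^2}\le Cr^5$. This improves the second part of (\ref{boot}), and so $t'=t_1$. The same replacement in the integral for $U$ gives the statement about the potential.
\end{proof}

We can now state the main result.

\begin{theorem}
Let $q_1,\dots,q_N$ be any collision-free solution of (\ref{newton}) on $[0,t_1]$, with any positive masses, and let $d$ be as above. There are $C,r_0>0$, and for each $0<r\le r_0$ a number $c_*(r)$, with the following property. For every $c\ge c_*(r)$ and every $\omega>-3/2$, the full Brans--Dicke equations (\ref{field}), (\ref{vlasov}) have an exact classical solution on $[0,t_1]\times\RR^3$, with $\tilde g\to\eta$ and $\Phi\to\Phi_\infty$ at spatial infinity, such that:
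\begin{enumerate}
\item[(i)] The matter consists of $N$ bodies of constant rest masses $m_I$. The body $I$ lies in $|x-q_I(t)|\le3r$, and its centre of rest mass $Z_I$ satisfies $\|Z_I-q_I\|_{C^2([0,t_1])}\le Cr^5$.
\item[(ii)] Wherever $\min_I|x-q_I(t)|\ge d$, the scalar field is the Newtonian potential:
\[
\Big|-(\omega+2)\,c^2\ln\frac{\Phi}{\Phi_\infty}+\sum_I\frac{m_I}{|x-q_I(t)|}\Big|\le Cr^5 .
\]
\item[(iii)] The centres obey Newton's law of gravitation:
\[
\Big|m_I\ddot Z_I+\sum_{J\ne I}m_Im_J\frac{Z_I-Z_J}{|Z_I-Z_J|^3}\Big|\le Cr^5 .
\]
\end{enumerate}
The existence statement, (i) and (iii) also hold for the Einstein--Vlasov system.
\end{theorem}

\begin{proof}
Fix $r$, and apply Proposition \ref{P1} to the datum $\sum_If_I^\circ$ of Proposition \ref{P2}. Let $C_r$ be a constant that bounds both the path estimate of Proposition \ref{P1} and $\eps^{-1}\|u-U\|_\infty$. It does not depend on $\beta$. Choose $c_*(r)$ so that $c\ge c_*(r)$ implies $\eps\le\eps_0$ and $C_r\eps\le r^5$.

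Define the body $I$ as the transport of $f_I^\circ$ by the relativistic flow. This flow is Hamiltonian, so the mass $m_I$ is conserved. The centres $Z_I$ and $\xi_I$ are the averages of the relativistic and the Newtonian particle paths with the same weight $f_I^\circ/m_I$. Corresponding paths differ by at most $r^5$ in $C^2$, so Proposition \ref{P2} gives (i). Statement (iii) follows from (i) and (\ref{newton}). By (\ref{frame}), $u=-(\omega+2)c^2\ln(\Phi/\Phi_\infty)$, and $|u-U|\le r^5$ gives (ii). The Einstein--Vlasov system is the case $\beta=0$.
\end{proof}

\section{Discussion}

The theorem shows to what extent the scalar field can be read as the Newtonian potential. By (\ref{ham}), a particle feels the potential $\beta u-\frac12h_{00}$. By (\ref{limit}), the scalar supplies the fraction $1/(2\omega+4)$ of it, and the Einstein-frame metric supplies the rest. The same estimate gives the familiar ratio $1-2\beta=(\omega+1)/(\omega+2)$ between the perturbations of $\tilde g_{ij}$ and $\tilde g_{00}$.

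The picture proposed in \cite{Kozyrev}, a scalar potential on a fixed Minkowski space, belongs to the endpoint $\beta=1$, that is, to the limit $\omega\to-3/2$ at fixed Newton constant. There the data of Lemma \ref{L1} and all the iterates have $h=0$. Hence $g=\eta$ exactly, and the scalar alone produces the motion.

No symmetry and no condition on the mass ratios has been assumed. Any finite collision-free piece of a periodic, scattering or chaotic Newtonian orbit is therefore realized, to any accuracy, in Brans--Dicke theory and in general relativity. The exponent 5 has a tidal origin: a field of relative strength $r^3$ deforms a body whose quadrupole moment scales as $r^2$. We have not proved that it is optimal.

The limits are taken in order, first $c\to\infty$ and then $r\to0$, and we give no explicit value of $c_*(r)$. The bodies are thus weakly self-gravitating in the relativistic sense, and they are prepared close to one particular ground state. Compact objects, post-Newtonian corrections and infinite time intervals are not covered.

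\end{document}
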